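# The exact leading correction to mean field for the Euclidean Minimum Matching problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\beta^E(d)$ be the constant governing the length of the minimum matching of many random points in $d$ dimensions, and let $\beta^{RL}(d)$ be its random link (mean field) approximation. We prove that, as $d\to\infty$,
$$\frac{\beta^E(d)}{\beta^{RL}(d)}=1-(\kappa+o(1))\,d^{-3/2}\Big(\frac34\Big)^{d/2},\qquad \kappa=\sqrt{\frac{3}{8\pi}}\;\Gamma(7/3)^3=0.583\ldots$$
The difference comes from triangles. Once the three-link term of Mézard and Parisi is included, the remaining error is at most a power of $d$ times $(16/27)^{d/2}$. In particular, mean field overestimates the length in all large dimensions, and long loops do not produce the conjectured error of order $1/d^2$.

PACS numbers: 75.50.Lk, 64.60.Cn, 02.60.Pn

---

Mean field theory is the usual starting point for frustrated disordered systems, and it is expected to improve as the dimension $d$ grows. Its error is much harder to determine. Corrections can often be arranged in a series of loop diagrams, but the smallness of each diagram says little about their sum. The Minimum Matching Problem (MMP) is a good test case, because its mean field theory is solved and the first corrections have been written down [11]. Boutet de Monvel and Martin [2] found by simulation that mean field is accurate to a few percent already at $d=2$ and $3$, and that three-link correlations account for most of the discrepancy there. They argued, however, that at large $d$ arbitrarily long loops cause an error of order $1/d^2$ which no finite order of the expansion can capture.

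Here we determine the error at large $d$, with proofs. First, we show that the three-link term is the true leading correction, all others together being exponentially smaller. Second, we evaluate it, obtaining the sign, exponential rate, power of $d$ and amplitude of the error. Third, we explain why long loops do not contribute at this order.

A matching of $N$ points splits them into pairs, one point being left over if $N$ is odd. The MMP asks for the smallest total length $L_{MM}$ of the pairs. In the *Euclidean* ensemble the points are independent and uniform in the unit cube, and $L_{MM}/N^{1-1/d}$ converges to a constant $\beta^E(d)$ [14]. The mean length has the same asymptotics for a Poisson number of points with periodic boundary conditions [16], which is the setting we use.

In the *random link* ensemble the lengths are independent, with density $dB_d\,l^{d-1}$ at small $l$, where $B_d$ is the volume of the unit ball. The solution of Mézard and Parisi [9,10] is
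$$\beta^{RL}=B_d^{-1/d}\,b,\qquad b=\frac d2\int G_de^{-G_d}\,\mathrm dx,\qquad G_d(x)=d\int (x+y)_+^{d-1}e^{-G_d(y)}\,\mathrm dy. \tag{1}$$
It was made rigorous by Aldous [1] at $d=1$ and by Wästlund [15] and Salez [13] at $d>1$. We need only Salez's theorem that the equation for $G_d$ has a unique solution when $d>1$. We put $F_d=e^{-G_d}$ and let $Y,Y_1,Y_2,Y_3$ be independent with $\Pr(Y>x)=F_d(x)$. Then $G_d(x)=\langle (x+Y)_+^d\rangle$.

Mézard and Parisi [11] derived the triangle correction to (1) with replicas, and Lucibello, Parisi and Sicuro [8] extended the calculation to all polygons. Each such diagram is exponentially small in $d$ [2,5], but these calculations do not control the sum of all diagrams. Rigorous high-dimensional limits are known for problems solved by greedy rules, such as spanning trees [12] and stable matchings [4].

To state our result, let $\mathrm dw$, $\mathrm dz$ denote the volume element of $\mathbb R^d$ divided by $B_d$. Define
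$$\Theta(x_1,x_2,x_3)=-\frac16\iint\big(\min\{x_1+x_2-|w|,\;x_1+x_3-|z|,\;x_2+x_3-|w-z|\}\big)_+\mathrm dw\,\mathrm dz, \tag{2}$$
and $\Delta=\langle\Theta(Y_1,Y_2,Y_3)\rangle$. After integration by parts, $\Delta$ is the triangle term of [8,11] evaluated on the solution of (1); the proofs do not use this identification. We shall prove that there is an absolute constant $C$ such that, for all large $d$,
$$\big|\beta^E-\beta^{RL}-B_d^{-1/d}\Delta\big|\le d^{\,C}(16/27)^{d/2}, \tag{3}$$
and that
$$\Delta/b\sim-\kappa\,d^{-3/2}(3/4)^{d/2}. \tag{4}$$
Since $16/27<3/4$, these give the formula in the abstract. To prove (3), we derive a cavity equation directly in a regularized Euclidean model, compare its solution with $F_d$, and then remove the regularization.

We begin with the regularized model. Fix $\delta=2^{-d}$, $k=2^{20}$, and any $\theta$ with $d^4\le\theta^d\le2d^4$. Space is a flat cubic torus whose volume $V$, measured as in (2), is large at fixed $d$. As in [15], a point $u$ may stay unmatched at a price $h_u$; as in disordered monomer-dimer models [6], the prices are random. With probability $1-\delta$ the point is *hard* and $h_u=\theta/2$. Otherwise it is *soft* and $h_u$ is uniform in $[-\theta/2,\theta/2]$. A point now includes its price, and integrals over points include the average over prices. Let $\eta$ be the Poisson process of intensity $\mathrm dy$.

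We write $A\lesssim B$, or $A=O^*(B)$, if $|A|\le d^{\,C}B$ for large $d$. The constant $C$ is absolute, so these bounds are uniform in $V$, $\theta$, positions, prices and thresholds. With $D_yf(\omega)=f(\omega+y)-f(\omega)$, we use Mecke's formula and the Poincaré inequality [7]:
$$\Big\langle\sum_{y\in\eta}f(y,\eta-y)\Big\rangle=\int\langle f(y,\eta)\rangle\,\mathrm dy,\qquad \mathrm{Var}\,f\le\int\langle (D_yf)^2\rangle\,\mathrm dy .$$

For a finite configuration $\omega$, let $M(\omega)$ be the minimum, over partial matchings, of the total length plus the prices of the unmatched points. The cavity field of an extra point $u$ is $X_u=D_uM$. Note that $D_yX_u=D_uX_y$. Considering the possible partners of $u$ gives
$$X_u(\omega)=\min\Big\{h_u,\ \min_{y\in\omega}\big(|u-y|-X_y(\omega-y)\big)\Big\}. \tag{5}$$
By induction $|X_u|\le\theta/2$, so only points $y$ within distance $\theta$ of $u$ matter in (5). Functionals written without an argument are evaluated at $\eta$. We let $X$ be the field of a point with a random price, and put $F(x)=\Pr(X>x)$ and $G(x)=\langle(x+X)_+^d\rangle$.

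Our first ingredient is a sum rule. If $\zeta$ is a Poisson process of soft points of density $\alpha$, then for *every* $\omega$ and $u$,
$$\int\big\langle|D_yX_u(\omega+\zeta)|\big\rangle_\zeta\,\mathrm dy\le\theta/\alpha. \tag{6}$$
This quantifies the familiar fact that adding a point changes the optimum along a single alternating path [15].

Indeed, by (5), $X_u$ is piecewise linear in the prices, and on each piece it equals a constant plus or minus one price. Hence $\sum_{y\in\zeta}|\partial X_u/\partial h_y|\le1$ almost surely. A point $y$ of price $-\theta/2$ has $X_y=-\theta/2$ in every configuration, so $D_yX_u=0$. Whatever the price of $y$, we therefore have
$$|D_yX_u(\omega+\zeta)|\le\int_{-\theta/2}^{\theta/2}\big|\partial X_u(\omega+\zeta+y)/\partial h_y\big|\,\mathrm dh_y.$$
Integrating over the position of $y$ and applying Mecke's formula to $\zeta$ gives (6).

The second ingredient is the rarity of loops. Let $\phi$ be the indicator of the ball of radius $\theta$, so that $\int\phi=\theta^d\lesssim1$, and let $\phi_j$ be its $j$-fold convolution. For $2\le j\le k+1$,
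$$\phi_j\lesssim\epsilon_j:=\big(j^{\,j-2}/(j-1)^{j-1}\big)^{d/2}. \tag{7}$$
To see this, bound $\phi(y)$ by $e^{a(1-|y|^2/\theta^2)}$. This gives $\phi_j\le\theta^{(j-1)d}e^{ja}[(\pi/a)^{d/2}/B_d]^{j-1}j^{-d/2}$. Then take $a=(j-1)d/(2j)$ and use Stirling's formula.

We have $\epsilon_3=(3/4)^{d/2}$ and $\epsilon_4=(16/27)^{d/2}$, so $\epsilon_3^2\le\epsilon_4$ and $\delta\le\epsilon_4$. Also $\epsilon_j\le(e/j)^{d/2}$, so $\epsilon_j\le\epsilon_4$ for $j\ge4$, and $\epsilon_k\le\delta^9$. Setting $\sigma_i=\delta+\sum_{j=i}^k\phi_j$, we obtain
$$\phi*\sigma_i\lesssim\sigma_{i+1},\qquad\int\phi\,\sigma_2\lesssim\epsilon_3,\qquad\int\phi\,\sigma_3\lesssim\epsilon_4,\qquad\int\phi_2\,\sigma_2\lesssim\epsilon_4. \tag{8}$$

Together, these ingredients bound the interaction of two points. Let $p(z,w)=\Pr(|D_wX_z|>\delta)$. By (5), this event requires either $|z-w|\le\theta$, or a point $y\in\eta$ within $\theta$ of $z$ such that $|D_wX_y(\eta-y)|>\delta$. Thus
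$$p(z,w)\le\phi(z-w)+\int\phi(z-y)\,p(y,w)\,\mathrm dy.$$
Iterate this $k$ times. Markov's inequality and (6), applied to the soft points of $\eta$, give $\int p(y,w)\,\mathrm dy\le\theta/\delta^2$. The remainder is therefore $O^*(\epsilon_k\delta^{-2})$, and $p(z,w)\lesssim\sigma_1(z-w)$.

We need this bound for the indicators $I_z(t)=\mathbf 1\{X_z>t\}$. The law of $X_y$ does not depend on the position of $y$, so integration over $|y-z|$ gives
$$\int\phi(y-z)\Pr\big(\big||y-z|-X_y-t\big|\le a\big)\,\mathrm dy\le2a\,d\,\theta^{d-1}. \tag{9}$$
Adding $w$ has two effects on (5) for $X_z$. It creates the new term $|z-w|-X_w$, and it shifts the old terms. Outside an event of probability $O^*(\sigma_2(z-w))$, no old term with $|y-z|\le\theta$ shifts by more than $\delta$, and by (9) none lies within $\delta$ of $t$. Consequently
$$\Pr\Big(I_z(t)(\eta+w)\ne\mathbf 1\big\{\min(X_z,\,|z-w|-X_w)>t\big\}\Big)\lesssim\sigma_2(z-w). \tag{10}$$
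In particular $\langle|D_wI_z(t)|\rangle\lesssim\sigma_1(z-w)$, and $\sigma_1$ can be replaced by $\sigma_2$ if $|z-w|>\theta$.

Next we derive an exact identity that replaces the independence assumption of the cavity method. It is a form of the Chen–Stein argument for Poisson approximation [3]. Fix a center $u$, taken as the origin, and a level $x\le\theta/2$. Put
$$g_y=I_y(|y|-x),\qquad n=\sum_{y\in\eta}g_y(\eta-y),\qquad Q=\int g_y\,\mathrm dy,\qquad Z_s=(1-s)^ne^{-(1-s)Q}.$$
We write $Q_u(x)$ when the center and level matter. We have $g_y\le\phi(y)$ and $\langle Q\rangle=G(x)$. As $s$ goes from $0$ to $1$, $Z_s$ goes from $e^{-Q}$ to $\mathbf 1\{n=0\}$. By (5) and (9), $I_u(x)=\mathbf 1\{h_u>x\}Z_1$ almost surely.

Let a superscript $w$ mean that all fields are computed with $w$ added, the sum in $n$ still running over $\eta$. For any bounded functional $U$, differentiation and Mecke's formula give
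$$\frac{\mathrm d}{\mathrm ds}\langle UZ_s\rangle=-\int\big\langle g_w\,[\,Z_s^w\,D_wU+U\,(Z_s^w-Z_s)\,]\big\rangle\,\mathrm dw. \tag{11}$$
To estimate the right side, define
$$\Lambda_w=\sum_{z\in\eta}|D_wg_z(\eta-z)|+\int|D_wg_z|\,\mathrm dz,$$
and let $\Lambda'_w$ be the part coming from $|z-w|>\theta$. Let $c_w$ count the points of $\eta$ within $\theta$ of both $u$ and $w$; it is Poisson with mean $\phi_2(w)$. By (8) and (10),
$$|Z_s^w-Z_s|\le\Lambda_w\le c_w+\phi_2(w)+\Lambda'_w,\qquad\langle\Lambda_w\rangle\lesssim\sigma_2(w),\qquad\langle\Lambda'_w\rangle\lesssim\sigma_3(w). \tag{12}$$
For $|U|\le1$, it follows that
$$\langle U(Z_s-e^{-Q})\rangle\lesssim\epsilon_3+\int\phi(w)\langle|D_wU|\rangle\,\mathrm dw. \tag{13}$$

The central estimate is that $Q$ hardly fluctuates:
$$\mathrm{Var}\,Q_u(x)\lesssim\epsilon_4. \tag{14}$$
For a nonnegative function $q_y(t)$, define
$$(\mathcal Tq)_u(x)=\int\mathbf 1\{h_y>t_y\}\,e^{-q_y(t_y)}\,\mathrm dy,\qquad t_y=|y-u|-x.$$
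Only $|y-u|\le\theta$ and $t_y<\theta/2$ contribute. We prove (14) by showing that $Q$ is close to $\mathcal TQ$, and then that $k$ applications of $\mathcal T$ suppress fluctuations.

Let $W=Q_0(x)-(\mathcal TQ)_0(x)$. Then $|W|\le\theta^d$, and $\langle|D_wW|\rangle\lesssim\sigma_2(w)$ by (10). Almost surely, $W$ is the integral over $y$ of $\mathbf 1\{h_y>t_y\}(Z_1-Z_0)$, taken with center $y$ and level $t_y$. Applying (11) at each such center with $U=W$ gives
$$\langle W^2\rangle\le\iint\phi(y)\phi(w-y)\,\big\langle|D_wW|+|W|\,\Lambda_{y,w}\big\rangle\,\mathrm dw\,\mathrm dy,$$
where $\Lambda_{y,w}$ denotes $\Lambda_w$ for the center $y$.

By (8) and (12), the terms containing $D_wW$ and $\Lambda'$ contribute $O^*(\epsilon_4)$. The rest is at most $\langle|W|\Sigma\rangle$, where
$$\Sigma=\sum_{z\in\eta}\rho(z)+\int\rho,\qquad\rho=\phi*(\phi\,\phi_2).$$
Since $\int\rho\lesssim\epsilon_3$ and $\rho\lesssim\phi_2$, we have $\langle\Sigma^2\rangle=\int\rho^2+4(\int\rho)^2\lesssim\epsilon_4$. The Cauchy–Schwarz inequality now gives $\langle W^2\rangle\lesssim\epsilon_4+(\epsilon_4\langle W^2\rangle)^{1/2}$. Hence $\langle W^2\rangle\lesssim\epsilon_4$.

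To apply the Poincaré inequality we smooth $Q$. Let $\zeta$ be an independent Poisson process of soft points of density $\delta^3$, let $\chi(a)=\min(1,a_+/\delta)$, and put
$$\bar Q_u(x)=\int\big\langle\chi\big(X_y(\eta+\zeta)-t_y\big)\big\rangle_\zeta\,\mathrm dy.$$
Add the points of $\zeta$ one at a time in random order, and apply (6) to the soft points of $\eta$. This gives $\langle|X_y(\eta+\zeta)-X_y(\eta)|\rangle\le\theta\delta^2$. With (9) we get $\langle|Q-\bar Q|\rangle\lesssim\delta$. As both quantities are at most $\theta^d$, also $\langle(Q-\bar Q)^2\rangle\lesssim\delta$.

By Minkowski's inequality, $\mathcal T$ is $\theta^d$-Lipschitz for the norm $\|q\|=\sup_{u,\,x\le\theta/2}\langle q_u(x)^2\rangle^{1/2}$. Since $k$ is a fixed number, telescoping gives $\|Q-\mathcal T^k\bar Q\|\lesssim\sqrt{\epsilon_4}$.

Now let $H(y,z)=\langle|D_zX_y(\eta+\zeta)|\rangle_\zeta$. By (6), for every $\eta$, its integral over either argument is at most $\theta\delta^{-3}$. The Lipschitz bounds on $\chi$ and on the exponential give
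$$|D_z(\mathcal T^k\bar Q)_u(x)|\le\delta^{-1}\int\phi_{k+1}(y-u)\,H(y,z)\,\mathrm dy.$$
The right side has supremum $O^*(\epsilon_k\delta^{-4})$ and integral $O^*(\delta^{-4})$ in $z$. The Poincaré inequality yields $\mathrm{Var}\,\mathcal T^k\bar Q\lesssim\epsilon_k\delta^{-8}\le\delta$, which completes the proof of (14).

A consequence is the approximate factorization
$$\langle I_w(t)I_z(t')Z_s\rangle=\langle I_w(t)\rangle\langle I_z(t')\rangle e^{-G(x)}+O^*\big(\sqrt{\epsilon_4}+\sigma_2(w)+\sigma_2(z)+\sigma_2(w-z)\big). \tag{15}$$
Indeed, (13) with $U=I_wI_z$, followed by (14), replaces $Z_s$ by $e^{-G(x)}$. The same two estimates at center $w$, with $U=I_z$ and with $U=1$, then factorize $\langle I_wI_z\rangle$.

Call $(w,z)$ a *triangle* if $|w|$, $|z|$ and $|w-z|$ are all at most $\theta$. Triangles have total volume $\phi_3(0)\lesssim\epsilon_3$. By (8), the error in (15) integrates over triangles to $O^*(\epsilon_3\sqrt{\epsilon_4}+\epsilon_4)=O^*(\epsilon_4)$.

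We can now obtain the cavity equation of the Euclidean model. For two fields $X_1,X_2$ put
$$a_1=x+X_1-|w|,\qquad a_2=x+X_2-|z|,\qquad a_3=X_1+X_2-|w-z|.$$
We claim that, for $x\le\theta/2$,
$$\Pr(n=0)=e^{-G(x)}\big(1+J(x)\big)+O^*(\epsilon_4), \tag{16}$$
$$J(x)=-\frac12\iint\Pr\big(0<\min(a_1,a_2)\le a_3\big)\,\mathrm dw\,\mathrm dz, \tag{17}$$
where in (17) $X_1$ and $X_2$ are independent copies of $X$. Only triangles contribute to (17), so $J\lesssim\epsilon_3$.

By (14), $\langle Z_0\rangle=e^{-G(x)}+O^*(\epsilon_4)$, so it remains to evaluate (11) with $U=1$. Write $Z_s$ as the product of $\prod_{z\in\eta}(1-sg_z(\eta-z))$ and $e^{-(1-s)Q}$. Expanding both factors to first order in the changes caused by $w$ gives
$$Z_s^w-Z_s=-s\sum_{z\in\eta}(Z_s^z\,D_wg_z)(\eta-z)-(1-s)Z_s\int D_wg_z\,\mathrm dz+R_w.$$
Let $r$ and $r'$ be the sum and the integral in $\Lambda_w$. The first expansion is exact if $r\le1$, and otherwise has error at most $2r$. The second has error at most $2r'\min(1,r')$, and the cross term is at most $r'\min(1,r)$. Hence
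$$|R_w|\le2r\mathbf 1\{r\ge2\}+3r'\min(1,\Lambda_w)\le2c_w(c_w-1)+3\phi_2(w)\Lambda_w+4\Lambda'_w.$$
Its mean is $O^*(\phi_2\sigma_2+\sigma_3)$, whose integral against $\phi$ is $O^*(\epsilon_4)$. Mecke's formula in $z$ therefore gives
$$\langle Z_1-Z_0\rangle=\int_0^1\!\mathrm ds\iint\big\langle D_wg_z\,[\,s\,g_w^zZ_s^z+(1-s)\,g_wZ_s\,]\big\rangle\,\mathrm dw\,\mathrm dz+O^*(\epsilon_4). \tag{18}$$

We make three replacements in (18), each of which costs $O^*(\epsilon_4)$ by (8). We discard the pairs with $|w-z|>\theta$, using (10). We replace $Z_s^z$ by $Z_s$, using (12). Finally, we use (10) to express $g_z^w$ and $g_w^z$ through $X_1=X_w$ and $X_2=X_z$:
$$D_wg_z\to-\mathbf 1\{0<a_2\le a_3\},\qquad g_w^z\to\mathbf 1\{a_1>\max(0,a_3)\}.$$
Since $g_w=\mathbf 1\{a_1>0\}$, the two terms of (18) now contain the events $\{0<a_2\le a_3<a_1\}$ and $\{0<a_2\le a_3,\ a_1>0\}$.

Both events are rectangles in the plane $(X_1,X_2)$, and their boundaries have positive probability only for a null set of $(w,z)$. So (15) allows us to treat the two fields as independent and to replace $Z_s$ by $e^{-G(x)}$. The integral over $s$ gives each event the weight $1/2$. After exchanging $w$ and $z$ in the first event, the two are disjoint with union $\{0<\min(a_1,a_2)\le a_3\}$. This proves (16).

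We turn to the random link solution, for which we need a tail bound uniform in $d$. Let $m$ be the median of $Y$. Then $G_d(m)=\ln2$ and $G_d(x)\ge\frac12(x+m)_+^d$, so $m\le\frac12+\frac1{2d}$. The variable $T=(m+Y)_+^d$ has mean $\ln2$ and satisfies $\Pr(T>v)\le e^{-v/2}$. Therefore $\langle T\mathbf 1\{T\le10\}\rangle\ge\ln2-12e^{-5}>\frac12$. Keeping only the event $0<T\le10$ in $\langle(x+Y)_+^d\rangle$, we obtain, for $x\ge\frac12+\frac1d$,
$$G_d(x)\ge\tfrac12\big(1+10^{-1/d}(x-m)\big)^d\ge\tfrac1{20}\big(x+\tfrac12\big)^d. \tag{19}$$

At $x=\theta/2$ the right side is at least $d^2/20$. Thus, for each fixed $a$ and all large $d$,
$$\big\langle(2+Y)^{ad}\,\mathbf 1\{Y>\theta/2\}\big\rangle\le\delta.$$
The lower tail is controlled by the same bound, since $1-F_d\le G_d$, and for $x\le-\theta/2$ only the event $Y>\theta/2$ contributes to $G_d(x)$. In the integrals below, passing between the real line and $S=(-\theta/2,\theta/2)$ therefore costs $O^*(\delta)$.

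To compare $F$ with $F_d$, define the operator $Kf(x)=d\int_S(x+y)_+^{d-1}f(y)\,\mathrm dy$. On $S$ we have $G=KF$ and $G_d=KF_d+O^*(\delta)$. We also have $F(x)=\Pr(n=0)+O(\delta)$ there. By (1) and (16), both $\Phi=F$ and $\Phi=F_d$ satisfy
$$\Phi=e^{-K\Phi}+O^*(\epsilon_3)\quad\text{on }S. \tag{20}$$

Use the variable $\xi=d(x-\frac12)$. Its range has length at most $2d$, and its upper end $\xi_{\max}$ satisfies $e^{\xi_{\max}}\sim\theta^{d/2}$, which is of order $d^2$. Uniformly on this range, the kernel of $K$ is
$$\big(1+(\xi+\xi')/d\big)_+^{d-1}=(1+o(1))\,e^{\xi+\xi'}+O(d^{-10}), \tag{21}$$
as one sees by treating $\xi+\xi'<-11\ln d$ separately. So $K\Phi=(1+o(1))\mu e^\xi+O(d^{-9})$, where $\mu=\int e^\xi\Phi\,\mathrm d\xi$ is taken over that range. Inserting (20) gives
$$\mu=\int e^\xi\exp\big(-(1+o(1))\mu e^\xi\big)\,\mathrm d\xi+o(1).$$
This implies first $\mu\le1+o(1)$, and then $\mu\ge1-o(1)$. Hence, for both functions,
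$$K\Phi=(1+o(1))\,e^\xi+O(d^{-9}). \tag{22}$$

Let $f=F-F_d$. Subtracting the two equations (20) gives $f=-\tau Kf+O^*(\epsilon_3)$, where $0<\tau\le2\exp(-e^\xi/2)$ by (22). Then $v=\tau^{1/2}Kf$ satisfies
$$(1+\tau^{1/2}K\tau^{1/2})\,v=O^*(\epsilon_3).$$
By (21), $\tau^{1/2}K\tau^{1/2}$ is within $o(1)$, in Hilbert–Schmidt norm, of a positive rank-one operator. Thus $\|v\|_2\lesssim\epsilon_3$. The equation for $f$ then gives, in turn, $\|f\|_1\lesssim\epsilon_3$, $\|Kf\|_\infty\lesssim\epsilon_3$ and $\|f\|_\infty\lesssim\epsilon_3$.

We may now linearize. Let $J_d$ be given by (17) with copies of $Y$ in place of $X$. The event in (17) is a union of two rectangles in the fields, and triangles have volume $O^*(\epsilon_3)$. Other pairs $(w,z)$ contribute to $J_d$ only when a field exceeds $\theta/2$. Hence $J-J_d\lesssim\epsilon_3^2+\delta$ on $S$, and (16) becomes
$$f+F_d\,Kf=F_dJ_d+O^*(\epsilon_4)\quad\text{on }S. \tag{23}$$

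We need only $\int f=\langle X\rangle-\langle Y\rangle$, and for this the adjoint equation can be solved explicitly. Put $\psi(x)=1-xG_d'(x)/d$, which is $O^*(1)$ on $S$. The density of $Y$ is $F_dG_d'$, so
$$d\int(x+y)_+^{d-1}F_d(y)\psi(y)\,\mathrm dy=G_d(x)-\big\langle Y(x+Y)_+^{d-1}\big\rangle=\frac{xG_d'(x)}d=1-\psi(x).$$
Multiplying (23) by $\psi$ and integrating, we get
$$\langle X\rangle-\langle Y\rangle=\int F_dJ_d\,\mathrm dx-\frac1d\langle YJ_d(Y)\rangle+O^*(\epsilon_4).$$

Differentiating (2) shows that $J_d(x)=3\langle\partial_1\Theta(x,Y_2,Y_3)\rangle$, so $\int F_dJ_d\,\mathrm dx=3\Delta$. The function $\Theta$ is symmetric and homogeneous of degree $2d+1$, so Euler's relation gives $\langle YJ_d(Y)\rangle=(2d+1)\Delta$.

To find $\langle Y\rangle$ we compute $\langle YG_d(Y)\rangle$ in two ways. By symmetry it equals $\frac12\langle(Y_1+Y_2)_+^{d+1}\rangle=\frac{d+1}2\int F_dG_d$. It is also the mean of the law with tail $(1+G_d)F_d$, namely $\langle Y\rangle+\int F_dG_d$. Thus $\langle Y\rangle=(1-1/d)\,b$, and altogether
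$$\langle X\rangle=(1-1/d)(b+\Delta)+O^*(\epsilon_4). \tag{24}$$

It remains to remove the regularization. Fix $\theta=d^{4/d}$, let the density of points be $\nu\in[1,2]$, and put $\mathcal E(\nu)=\langle M\rangle/V$. The derivative $\mathcal E'(\nu)$ is the mean cavity field. Multiplying all lengths and prices by $\nu^{1/d}$ restores unit density, with a cutoff in the allowed range. So $\mathcal E'(\nu)$ is $\nu^{-1/d}$ times (24), and
$$\mathcal E(2)-\mathcal E(1)=(2^{1-1/d}-1)(b+\Delta)+O^*(\epsilon_4). \tag{25}$$

Let $N'$ be the number of unmatched points in an optimum for $M$. An unmatched hard point has field $\theta/2$, and hence $n=0$ at level $\theta/2$. By (16) and (22) this has probability $O^*(\epsilon_4)$. Soft points have density at most $2\delta$. Therefore $\langle N'\rangle/V\lesssim\epsilon_4$.

The torus has side $\ell\le2V^{1/d}$. Among any $j\ge2$ of its points, two are within $4\sqrt d\,\ell\,j^{-1/d}$, as one sees by cutting it into fewer than $j$ equal cubes. Pairing the unmatched points greedily thus gives
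$$M-\theta/2\le L_{MM}\le M+\theta N'/2+16\sqrt d\;V\,(N'/V)^{1-1/d}.$$
By Jensen's inequality, and since $\epsilon_4^{-1/d}$ is a constant, $\langle L_{MM}\rangle/V=\mathcal E(\nu)+O^*(\epsilon_4)$ for large $V$. As $V\to\infty$, the left side tends to $\nu^{1-1/d}B_d^{1/d}\beta^E$. Comparison with (25) gives $B_d^{1/d}\beta^E=b+\Delta+O^*(\epsilon_4)$. Since $B_d^{-1/d}=O(\sqrt d)$, this proves (3).

Our last task is to evaluate $\Delta$ at large $d$. In terms of the sides $l_1,l_2,l_3$ and the area $A$ of the triangle $(0,w,z)$,
$$\mathrm dw\,\mathrm dz=d^2s_d\;l_1l_2l_3\,(2A)^{d-3}\,\mathrm dl_1\mathrm dl_2\mathrm dl_3,\qquad s_d=\frac{\Gamma(d/2)}{\sqrt\pi\,\Gamma((d-1)/2)}\sim\sqrt{\frac d{2\pi}}.$$
Put $l_i=1+\lambda_i/d$ and $Y_i=\frac12+\xi_i/d$, and write $l_1l_2l_3(2A)^{d-3}=(\sqrt3/2)^{d-3}\,\Pi_d(\lambda)$, with $\Pi_d=0$ if no such triangle exists. At the unit equilateral triangle $\partial\ln A/\partial l_i=2/3$, so $\Pi_d\to e^{\frac23(\lambda_1+\lambda_2+\lambda_3)}$.

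The inequality $2A\le\frac{\sqrt3}2(l_1l_2l_3)^{2/3}$ gives $\Pi_d\le\prod_i(e^{\lambda_i/2}+e^{2\lambda_i/3})$ for $d\ge6$. The integral over $\lambda$ arising from (2) is therefore bounded by a constant times $\prod_i(1+e^{4\xi_i/3})$, and by dominated convergence it tends to
$$\int_0^\infty\mathrm dt\prod_{i<j}\tfrac32\,e^{\frac23(\xi_i+\xi_j-t)}=\tfrac{27}{16}\,e^{\frac43(\xi_1+\xi_2+\xi_3)}.$$
By (22), each $e^{\xi_i}$ converges in law to a standard exponential variable. By (19), $\langle e^{2\xi_i}\rangle$ is bounded in $d$, so we may take the limit inside the average. We find
$$\Delta\sim-\frac16\,d^{-2}s_d\Big(\frac{\sqrt3}2\Big)^{d-3}\,\frac{27}{16}\,\Gamma(7/3)^3\sim-\frac\kappa2\,d^{-3/2}\Big(\frac34\Big)^{d/2}.$$
Finally $b=\langle Y\rangle/(1-1/d)\to\frac12$, which proves (4).

The proof shows why long loops are harmless. The sum rule (6) allows the total influence of a point to grow as the regularization is removed, but no faster than $1/\delta$. A chain of $k$ links spreads that influence over a volume of order $(k/e)^{d/2}$, by (7). A fixed $k$ therefore suffices even when $\delta$ is exponentially small.

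It follows from (3) and (4) that $\beta^E$ and $\beta^{RL}$ agree to all orders in $1/d$, contrary to the arguments of [2,5]. The Euclidean $1/d^2$ coefficient left open in [2] is thus the random link coefficient computed there. The simulations do not conflict with this. At $d=10$ our asymptotic formula gives a relative error of $0.44\%$, against the $0.37\%$ reported in [2]. This comparison is only indicative, since our remainder bound is not effective at such small $d$.

In summary, we have proved that the random link approximation overestimates the Euclidean minimum matching constant in all large dimensions, by a relative amount asymptotic to $\kappa\,d^{-3/2}(3/4)^{d/2}$. The three-link term of Mézard and Parisi accounts for this difference, up to a remainder of at most $d^{\,C}(16/27)^{d/2}$. That exponential scale is the weight of a four-link loop. We expect it to be the true order of the remainder, but have not proved this. It also remains open whether $\beta^E(d)<\beta^{RL}(d)$ for every $d\ge2$.

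---

[1] D. Aldous. The $\zeta(2)$ limit in the random assignment problem. *Random Struct. Algorithms*, 18:381–418, 2001.

[2] J. H. Boutet de Monvel and O. C. Martin. Mean field and corrections for the Euclidean Minimum Matching problem. *Phys. Rev. Lett.*, 79:167–170, 1997. arXiv:cond-mat/9701182.

[3] L. H. Y. Chen. Poisson approximation for dependent trials. *Ann. Probab.*, 3:534–545, 1975.

[4] A. E. Holroyd, J. B. Martin, and Y. Peres. Stable matchings in high dimensions via the Poisson-weighted infinite tree. arXiv:1708.04519.

[5] J. Houdayer, J. H. Boutet de Monvel, and O. C. Martin. Comparing mean field and Euclidean matching problems. *Eur. Phys. J. B*, 6:383–393, 1998.

[6] W.-K. Lam and A. Sen. Central limit theorem in disordered monomer-dimer model. arXiv:2208.02151.

[7] G. Last and M. Penrose. *Lectures on the Poisson Process*. Cambridge University Press, 2017.

[8] C. Lucibello, G. Parisi, and G. Sicuro. One-loop diagrams in the random Euclidean matching problem. *Phys. Rev. E*, 95:012302, 2017.

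[9] M. Mézard and G. Parisi. Replicas and optimization. *J. Phys. Lett. France*, 46:L771–L778, 1985.

[10] M. Mézard and G. Parisi. Mean-field equations for the matching and the travelling salesman problems. *Europhys. Lett.*, 2:913–918, 1986.

[11] M. Mézard and G. Parisi. The Euclidean matching problem. *J. Phys. France*, 49:2019–2025, 1988.

[12] M. D. Penrose. The random minimal spanning tree in high dimensions. *Ann. Probab.*, 24:1903–1925, 1996.

[13] J. Salez. The Mézard–Parisi equation for matchings in pseudo-dimension $d>1$. *Electron. Commun. Probab.*, 20, 2015. arXiv:1409.2813.

[14] J. M. Steele. Subadditive Euclidean functionals and nonlinear growth in geometric probability. *Ann. Probab.*, 9:365–376, 1981.

[15] J. Wästlund. Replica symmetry of the minimum matching. *Ann. of Math.*, 175:1061–1091, 2012.

[16] J. E. Yukich. *Probability Theory of Classical Euclidean Optimization Problems*. Lecture Notes in Mathematics 1675. Springer, 1998.
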